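# Asymptotic property C for wreath products and solvable groups, and its failure for the Grigorchuk group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zhu and Wu proved that $\mathbb Z\wr\mathbb Z$ has asymptotic property C, with transfinite asymptotic dimension at most $\omega+1$. We show that this dimension equals $\omega+1$. More generally, the $n$-th power of the $k$-fold iterated wreath product $(\cdots(\mathbb Z\wr\mathbb Z)\wr\cdots)\wr\mathbb Z$ has dimension $\omega\cdot k+n$. We prove that asymptotic property C is preserved by restricted wreath products and holds for all countable solvable groups. We also prove that it fails for the Grigorchuk group and for Thompson's group $F$. Hence property A does not imply asymptotic property C for finitely generated groups.

## 1. Introduction

Asymptotic property C (APC) was introduced by Dranishnikov [Dr], who proved that it implies Yu's property A for spaces of bounded geometry. Radul [R] defined the transfinite asymptotic dimension $\operatorname{trasdim}X$. It extends $\operatorname{asdim}X$, and it is a countable ordinal exactly when $X$ has APC.

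### Previous results

- Zhu and Wu [ZW] proved that $\operatorname{trasdim}(\mathbb Z\wr\mathbb Z)\le\omega+1$. This leaves the two possible values $\omega$ and $\omega+1$.
- Yamauchi [Ya] proved APC for $\bigoplus_{\mathbb N}\mathbb Z$. Davila [Da] extended this to countable direct sums of countable groups of finite asymptotic dimension.
- APC is preserved by finite direct products [BN, Da] and by free products [BN].
- An extension has APC if the quotient has APC and the kernel has finite asymptotic dimension [BN, BG]. This hypothesis on the kernel already fails for $\mathbb Z\wr\mathbb Z\to\mathbb Z$.
- Exact values above $\omega$, such as $\omega+k$ and $\omega\cdot2$, are known for specially constructed metric spaces; see for example [WZ].

To our knowledge, the only groups previously known to fail APC were groups without property A.

### New results

All groups are countable and all wreath products are restricted. Put $\Gamma_0=\mathbb Z$ and $\Gamma_k=\Gamma_{k-1}\wr\mathbb Z$.

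**Theorem A.** For all $k\ge0$ and $n\ge1$,
$$\operatorname{trasdim}(\Gamma_k^{\,n})=\omega\cdot k+n .$$
In particular $\operatorname{trasdim}(\mathbb Z\wr\mathbb Z)=\omega+1$. Moreover, $\operatorname{trasdim}(A\wr\mathbb Z)=\omega+1$ for every infinite finitely generated group $A$ of finite asymptotic dimension.

**Theorem B.**

1. The group $A\wr B$ has APC if and only if $A$ and $B$ do. If $\operatorname{asdim}A<\infty$ and $B$ has APC, then $\operatorname{trasdim}(A\wr B)\le\omega+\operatorname{trasdim}B$.
2. Let $N$ be a normal subgroup of $G$ whose finitely generated subgroups are virtually nilpotent. If $G/N$ has APC, then so does $G$, and $\operatorname{trasdim}G\le\omega+\operatorname{trasdim}(G/N)$.
3. Every solvable group has APC. The values of $\operatorname{trasdim}$ on solvable groups of derived length at most $k$ are exactly the ordinals $\le\omega\cdot k$.

Each of (1) and (2) contains the theorem of [ZW] as a special case. Neither proof uses that theorem.

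**Theorem C.** Let $Y_0,Y_1,\dots$ be unbounded connected graphs such that $Y_{j+1}\times Y_{j+1}$ coarsely embeds in $Y_j$ for every $j$. Then $Y_0$ does not have APC. In particular, APC fails for the first Grigorchuk group, for every finitely generated branch group, and for Thompson's group $F$.

The Grigorchuk group is amenable, so it has property A [Yu]. Thus **property A does not imply APC, even for finitely generated amenable groups**.

We do not decide whether finite decomposition complexity implies APC (see [DZ]), or whether APC is preserved by all group extensions.

The upper bounds come from cutting cosets along walls, placed so that the walls in nearby cosets avoid each other. The idea of shifting walls from coset to coset goes back to [Ya] and is also used in [ZW]. The lower bounds all come from Lemma 5.3, which concerns tensor powers of the space of 1-chains of a graph.

## 2. Conventions

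Metrics are integer-valued, scales are positive integers, and neighborhoods are closed. Finite products carry the maximum metric.

A map $\varphi$ is a *coarse embedding* if $d(\varphi x,\varphi y)$ is bounded in terms of $d(x,y)$, and conversely. Each countable group $G$ carries a proper left-invariant metric, unique up to coarse equivalence, and injective homomorphisms are coarse embeddings. We write $|g|=d(1,g)$, and $\beta_G(t)$ for the number of elements of length at most $t$.

A family of sets is *$r$-disjoint* if distinct members are at distance $>r$. Using $\ge r$ instead only shifts all scales by one. An *$r$-path* is a finite sequence of points with consecutive distances at most $r$. The *$r$-components* of a set are its maximal subsets connected by $r$-paths. They form an $r$-disjoint family.

Call a finite sequence of scales $s=(r_1,\dots,r_j)$ *good* for a nonempty space $X$ if $X$ is covered by uniformly bounded families $\mathcal U_1,\dots,\mathcal U_j$, where $\mathcal U_i$ is $r_i$-disjoint. Otherwise call $s$ *bad*. The empty sequence is bad. Taking initial segments and increasing entries both preserve badness.

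The space $X$ has *APC* if every infinite sequence of scales has a good initial segment. In that case the tree of bad sequences is well-founded. For bad $s$ put
$$\rho_X(s)=\sup\{\rho_X(s,r)+1:\ (s,r)\text{ is bad}\},\qquad \operatorname{trasdim}X=\rho_X(\varnothing),$$
where the supremum of the empty set is $0$.

Radul's definition is the rank of the subtree of bad sequences with distinct entries. This is the same ordinal, because passing to partial sums embeds the whole tree in that subtree. If $\operatorname{asdim}X$ is finite, it equals $\operatorname{trasdim}X$. Pulling back covers shows that APC passes to coarsely embedded spaces, and that $\operatorname{trasdim}$ is monotone under coarse embeddings.

We use three published results.

- **Products** [BN, Da]. A finite product of spaces with APC has APC.
- **Growth** [Ba]. If $H$ is a finitely generated virtually nilpotent group with a word metric, there are an integer $\nu\ge0$ and $c_0\ge1$ with $c_0^{-1}t^\nu\le\beta_H(t)\le c_0t^\nu$ for all $t\ge1$.
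- **Lovász local lemma** [AS, Ch. 5]. Consider finitely many events determined by independent random variables. Suppose each has probability at most $p$ and shares variables with at most $\Delta$ others. If $ep(\Delta+1)\le1$, then some outcome avoids all the events. By compactness, the same holds for infinitely many events if each depends on finitely many finite-valued variables.

**Lemma 2.1.** Let $Q$ have APC, and let $\theta$ be a function from scales to scales, applied to sequences entrywise. Suppose that whenever $\theta(s)$ is good for $Q$, there is $m$ such that $(s,R,\dots,R)$, with $m$ copies of $R$, is good for $X$ for every $R$. Then $X$ has APC and $\operatorname{trasdim}X\le\omega+\operatorname{trasdim}Q$.

*Proof.* If $\theta(s)$ is good for $Q$, then every extension of $s$ by $m$ entries is good for $X$. Hence $X$ has APC. Moreover, $\rho_X(s)<\omega$ if such an $s$ is bad for $X$.

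Now let $s$ be bad for $X$ and $\theta(s)$ be bad for $Q$. We show $\rho_X(s)\le\omega+\rho_Q(\theta(s))$ by induction on $\rho_Q(\theta(s))$. Let $(s,r)$ be bad for $X$. If $\theta(s,r)$ is good for $Q$, then $\rho_X(s,r)+1<\omega$. Otherwise
$$\rho_X(s,r)+1\le\omega+\rho_Q(\theta(s,r))+1\le\omega+\rho_Q(\theta(s)).$$
This completes the induction. Take $s=\varnothing$. ∎

## 3. Extensions

Let $N\trianglelefteq G$ be as in Theorem B(2), and let $\pi:G\to Q=G/N$ be the quotient map. Give $Q$ the length $|q|=\min\{|g|:\pi(g)=q\}$, so that $\pi$ is 1-Lipschitz.

**Proposition 3.1.** Let $\mathcal V$ be a uniformly bounded $r$-disjoint family in $Q$, and let $X=\pi^{-1}(\bigcup\mathcal V)$. There is $\nu\ge0$ such that, for every $R$, some $W\subset X$ has the following properties.

1. The $r$-components of $X\setminus W$ are uniformly bounded.
2. $W$ is covered by $\nu$ uniformly bounded $R$-disjoint families.

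The walls will be spheres of random radii. Combining random ball decompositions with the local lemma is a known technique for spaces of polynomial growth; see [KL]. Here only the components of $X$ have polynomial growth, and the growth of $G$ is arbitrary.

*Proof.* **Step 1: coordinates on components.** Let $D$ bound the diameters of the members of $\mathcal V$. Let $H$ be the subgroup generated by the finite set $\{h\in N:|h|\le2D+r\}$, and let $d_H$ be the corresponding word metric. Choose a section $\sigma:Q\to G$ of $\pi$ with $|\sigma(q)|=|q|$.

Let $C$ be an $r$-component of $X$, and fix $g_C\in C$. The set $\pi(C)$ lies in one member of $\mathcal V$. For $g\in C$ put
$$u(g)=\sigma(\pi(g_C^{-1}g)),\qquad p_C(g)=g_C^{-1}g\,u(g)^{-1}\in N .$$
Then $|u(g)|\le D$, $p_C(g_C)=1$, and
$$p_C(g)^{-1}p_C(g')=u(g)\,g^{-1}g'\,u(g')^{-1}.$$
It follows that $p_C$ takes values in $H$ and has these properties:

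- If $d(g,g')\le r$, then $d_H(p_C(g),p_C(g'))\le1$.
- $p_C$ is at most $\beta_G(D)$-to-one.
- $d(g,g')\le2D+(2D+r)\,d_H(p_C(g),p_C(g'))$.

Let $\nu$ be the growth degree of $H$. If $\nu=0$, then $H$ is finite and $W=\varnothing$ works. Assume $\nu\ge1$ and fix $R$.

**Step 2: walls.** Let $L\ge2$ be an integer, to be chosen below. Let $E\subset H$ be a maximal set with pairwise $d_H$-distances $>L$. For each pair $\alpha=(C,h)$, where $C$ is an $r$-component of $X$ and $h\in E$, put
$$K_\alpha=\{g\in C:d_H(p_C(g),h)\le2L\}.$$
These sets are uniformly bounded in $G$.

The balls of radius $L/2$ about the points of $E$ are disjoint. Hence the growth estimate gives constants $c_1,c_2$, independent of $L$, such that each point lies in $K_\alpha$ for at most $c_1$ indices $\alpha$, and $|K_\alpha|\le c_2L^\nu$.

Choose $t_\alpha\in\{L+1,\dots,2L\}$ independently and uniformly, and put
$$W_\alpha=\{g\in C:d_H(p_C(g),h)=t_\alpha\}\subset K_\alpha,\qquad W=\bigcup_\alpha W_\alpha .$$

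Property 1 holds for every outcome. Indeed, consider an $r$-path in $X\setminus W$ starting at $g\in C$, and choose $h\in E$ with $d_H(p_C(g),h)\le L$. Along the path, the integer $d_H(p_C(\cdot),h)$ changes by at most one at each step and never equals $t_{(C,h)}$. So the path stays in $K_{(C,h)}$.

**Step 3: the local lemma.** Put $b=\beta_G(\nu R)$. For $g\in G$, let $\mathcal E_g$ be the event that the ball of radius $\nu R$ about $g$ meets $W_\alpha$ for at least $\nu+1$ indices $\alpha$.

This event depends only on those $t_\alpha$ for which $K_\alpha$ meets the ball. There are at most $c_1b$ such indices. For each of them, $W_\alpha$ meets the ball with probability at most $b/L$. Therefore
$$\Pr(\mathcal E_g)\le(c_1b^2/L)^{\nu+1}.$$
Each variable is used by at most $bc_2L^\nu$ events. So each event shares variables with at most $c_1c_2b^2L^\nu$ others. For large $L$ the local lemma applies. Fix such an $L$, and an outcome in which no $\mathcal E_g$ occurs.

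**Step 4: covering $W$.** For $g\in W$ and $0\le l\le\nu$, let $I_l(g)$ be the set of $\alpha$ such that $W_\alpha$ meets the ball of radius $lR$ about $g$. These $\nu+1$ sets are nested and nonempty, and each has at most $\nu$ elements. Thus $I_l(g)=I_{l+1}(g)$ for some $l<\nu$.

For $0\le l<\nu$, let $\mathcal W_l$ consist of the sets
$$W_{l,I}=\{g\in W:I_l(g)=I_{l+1}(g)=I\},\qquad I\neq\varnothing .$$
These $\nu$ families cover $W$. They are uniformly bounded, since $W_{l,I}$ lies in the $lR$-neighborhood of $K_\alpha$ for any $\alpha\in I$.

Suppose that $g\in W_{l,I}$, $g'\in W_{l,I'}$ and $d(g,g')\le R$. Then $I=I_l(g)\subset I_{l+1}(g')=I'$, and symmetrically $I'\subset I$. Hence $\mathcal W_l$ is $R$-disjoint. ∎

**Proof of Theorem B(2).** Let $s=(r_1,\dots,r_j)$ be good for $Q$, with covering families $\mathcal V_1,\dots,\mathcal V_j$. Apply Proposition 3.1 to each $\mathcal V_i$, obtaining $\nu_i$. For every $R$, the set $\pi^{-1}(\bigcup\mathcal V_i)$ is covered by one $r_i$-disjoint family and $\nu_i$ families that are $R$-disjoint, all uniformly bounded. Lemma 2.1 applies with $\theta=\mathrm{id}$ and $m=\sum_i\nu_i$. ∎

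The terms of the derived series of a normal subgroup are normal in the whole group. So induction gives the following.

**Corollary 3.2.** If $N\trianglelefteq G$ is solvable of derived length at most $k$ and $G/N$ has APC, then $G$ has APC and
$$\operatorname{trasdim}G\le\omega\cdot k+\operatorname{trasdim}(G/N).$$

## 4. Wreath products

Write the elements of $G=A\wr B$ as $(x,b)$, where $b\in B$ and $x:B\to A$ is finitely supported. The product is
$$(x,b)(y,c)=\big(t\mapsto x(t)y(b^{-1}t),\ bc\big).$$
Call $g=(x,b)$ and $g'=(x',b')$ *$\kappa$-close* if

- $d(b,b')\le\kappa$,
- $d(x(t),x'(t))\le\kappa$ for all $t$, and
- $x(t)=x'(t)$ whenever $d(b,t)>\kappa$.

This says that $g^{-1}g'$ lies in a finite set depending only on $\kappa$, and these finite sets exhaust $G$. Hence the distance between $\kappa$-close points is bounded in terms of $\kappa$. Conversely, for every $T$ there is a scale $\kappa(T)$ such that points at distance at most $T$ are $\kappa(T)$-close.

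**Proposition 4.1.** Suppose $A$ has APC. Let $\mathcal V$ be a uniformly bounded $2\kappa(r)$-disjoint family in $B$, and let $X=\{(x,b):b\in\bigcup\mathcal V\}$. For every sequence of scales $T_1,T_2,\dots$ there are $m$ and uniformly bounded families $\mathcal W_1,\dots,\mathcal W_m$ such that:

1. $\mathcal W_i$ is $T_i$-disjoint for each $i$.
2. The $r$-components of $X\setminus\bigcup_i\bigcup\mathcal W_i$ are uniformly bounded.

If $\operatorname{asdim}A<\infty$, then $m$ can be chosen independently of the sequence $(T_i)$.

The walls will be separated by the residues of one global sum, as in the folklore modular strategy for hat-guessing games.

*Proof.* **Step 1: leaves.** Put $\kappa=\kappa(r)$. For $V\in\mathcal V$, let $F_V$ be the $\kappa$-neighborhood of $V$. These sets are pairwise disjoint, and their cardinalities are bounded by some $q$. Let $x_V\in A^q$ list the values of $x$ on $F_V$ in a fixed order, padded with identity elements.

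A *leaf over $V$* is a set
$$\Lambda(V,\xi)=\{(x,b):b\in V,\ x|_{B\setminus F_V}=\xi\},$$
where $\xi:B\setminus F_V\to A$ is finitely supported. The leaves partition $X$. They have the following properties.

**(a)** Two points of $X$ at distance at most $r$ lie in the same leaf.

**(b)** If $d((x,b),(x',b'))\le T$, then $d(x_V,x'_V)\le\kappa(T)$ for every $V$. Moreover, $x_V\ne x'_V$ for at most $\beta_B(\kappa(T))$ members $V$.

**(c)** For two points of one leaf over $V$, their distance in $G$ is bounded in terms of $d(x_V,x'_V)$, uniformly over all leaves.

**(d)** For every $T$, the leaves can be colored with finitely many colors so that distinct leaves of the same color are at distance $>T$.

Properties (a)–(c) follow directly from the description of closeness.

For (d), first join distinct members of $\mathcal V$ at distance at most $\kappa(T)$. This graph has bounded degree, so it has a finite proper coloring. Next fix $V$, and join distinct leaves over $V$ at distance at most $T$. If $\Lambda(V,\xi)$ and $\Lambda(V,\xi')$ are joined, then $\xi'$ differs from $\xi$ only on the $\kappa(T)$-neighborhood of $V$, and by at most $\kappa(T)$ in each coordinate. These graphs therefore have degrees bounded independently of $V$, so they have proper colorings with a common finite palette. Color each leaf by the pair consisting of this color and the color of $V$. This proves (d).

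**Step 2: constants.** For each $i$, take a coloring $\chi_i$ as in (d) for $T=T_i$, with values in $\{0,\dots,M_i-1\}$. Put
$$\lambda_i=\kappa(T_i)\,\beta_B(\kappa(T_i)),\qquad P_i=\lambda_i+\kappa+1,\qquad S_i=2(M_iP_i+\kappa)+\kappa(T_i).$$
The group $A^q$ has APC. So it is covered by uniformly bounded families $\mathcal U_1,\dots,\mathcal U_m$, where $\mathcal U_i$ is $S_i$-disjoint. We may assume that the families and their members are nonempty. If $\operatorname{asdim}A<\infty$, we can take $m=\operatorname{asdim}(A^q)+1$.

**Step 3: walls.** Let $f_i=d(\cdot,\bigcup\mathcal U_i)$ on $A^q$, and define
$$\Phi_i(x,b)=\sum_{V\in\mathcal V}\big(f_i(x_V)-f_i(1)\big).$$
Only finitely many terms are nonzero. Since $f_i$ is 1-Lipschitz, (b) gives
$$d(g,g')\le T_i\ \Longrightarrow\ |\Phi_i(g)-\Phi_i(g')|\le\lambda_i. \tag{4.1}$$

On a leaf $\Lambda$ over $V$ we have $\Phi_i(x,b)=f_i(x_V)+c_{i,\Lambda}$ for an integer constant $c_{i,\Lambda}$. Choose $a_{i,\Lambda}\in\{1,\dots,M_iP_i\}$ with
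$$a_{i,\Lambda}+c_{i,\Lambda}\equiv\chi_i(\Lambda)P_i\pmod{M_iP_i}.$$
Let $\mathcal W_i$ consist of the sets
$$W_i(\Lambda,U)=\{(x,b)\in\Lambda:\ a_{i,\Lambda}\le d(x_V,U)\le a_{i,\Lambda}+\kappa\},$$
where $V\in\mathcal V$, $\Lambda$ is a leaf over $V$, and $U\in\mathcal U_i$. By (c), this family is uniformly bounded.

On $W_i(\Lambda,U)$, the choice of $S_i$ ensures that $f_i(x_V)=d(x_V,U)$. So on this set
$$\Phi_i\in\chi_i(\Lambda)P_i+[0,\kappa]\pmod{M_iP_i}. \tag{4.2}$$

To see that $\mathcal W_i$ is $T_i$-disjoint, take $g=(x,b)\in W_i(\Lambda,U)$ and $g'=(x',b')\in W_i(\Lambda',U')$ with $(\Lambda,U)\ne(\Lambda',U')$.

- If $\chi_i(\Lambda)\ne\chi_i(\Lambda')$, then (4.2) gives $|\Phi_i(g)-\Phi_i(g')|\ge P_i-\kappa>\lambda_i$. So $d(g,g')>T_i$ by (4.1).
- If the leaves are distinct and have the same color, then $d(g,g')>T_i$ by (d).
- If $\Lambda=\Lambda'$, then $U\ne U'$ and $d(x_V,x'_V)>S_i-2(M_iP_i+\kappa)=\kappa(T_i)$. So $d(g,g')>T_i$ by (b).

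**Step 4: the complement.** Consider an $r$-path in $X$ that avoids all the walls. By (a), it lies in one leaf $\Lambda$, say over $V$. At its initial point, $x_V\in U$ for some $i$ and some $U\in\mathcal U_i$.

Along the path, $d(x_V,U)$ starts at $0$, changes by at most $\kappa$ at each step, and avoids the interval $[a_{i,\Lambda},a_{i,\Lambda}+\kappa]$. It therefore stays below $a_{i,\Lambda}\le M_iP_i$. By (c), such paths have uniformly bounded diameter. ∎

**Proof of Theorem B(1).** The groups $A$ and $B$ embed in $G$, which gives one implication.

Conversely, suppose both have APC, and let scales $R_1,R_2,\dots$ be given. Cover $B$ by uniformly bounded families $\mathcal V_1,\dots,\mathcal V_j$, where $\mathcal V_i$ is $2\kappa(R_i)$-disjoint. Apply Proposition 4.1 to $\mathcal V_1,\dots,\mathcal V_j$ in turn, with $r=R_i$ for $\mathcal V_i$. Each time, take for $(T_1,T_2,\dots)$ the unused tail of $R_{j+1},R_{j+2},\dots$. The $j$ families of components, followed by all the families of walls, show that an initial segment of $(R_i)$ is good for $G$.

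If $\operatorname{asdim}A<\infty$, the number of wall families does not depend on their scales. So Lemma 2.1 applies with $Q=B$ and $\theta(r)=2\kappa(r)$. ∎

## 5. Flows in several variables

From now on, a *graph* is a connected simple graph, identified with its vertex set and equipped with the path metric. A finite product of graphs with the maximum metric is again a graph. Finitely generated groups are viewed as Cayley graphs.

Let $C_0(Y)$ and $C_1(Y)$ be the spaces of finite real 0-chains and 1-chains of a graph $Y$. Thus $[v,u]=-[u,v]$ and $\partial[u,v]=v-u$. Fix an orientation of each edge, to obtain a basis of $C_1(Y)$. For $h:Y\to\mathbb R$, let $\delta h$ be the linear functional with $\delta h([u,v])=h(v)-h(u)$.

We call a basis element $e_1\otimes\dots\otimes e_n$ of $C_1(Y)^{\otimes n}$ a *cube*. Its vertices form a subset of $Y^n$ of diameter 1. The *cubes of* $z\in C_1(Y)^{\otimes n}$ are those with nonzero coefficient, and $\operatorname{supp}z\subset Y^n$ is the set of their vertices. Write $\partial_i$ for $\partial$ applied in the $i$-th tensor factor.

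**Definition.** Let $A_0,A_1\subset Y$ be disjoint and nonempty. An *$n$-flow in $Y$ from $A_0$ to $A_1$* is an element $z\in C_1(Y)^{\otimes n}$ satisfying two conditions.

**(F1)** For every $i$,
$$\partial_iz\in C_1(Y)^{\otimes(i-1)}\otimes C_0(A_0\cup A_1)\otimes C_1(Y)^{\otimes(n-i)}.$$

**(F2)** $(\delta h)^{\otimes n}(z)=1$, where $h:Y\to\mathbb R$ equals $0$ on $A_0$ and $1$ on $A_1$.

The *gap* of the flow is $d(A_0,A_1)$.

By (F1), the value in (F2) does not depend on the choice of $h$, as one sees by changing $h$ in one factor at a time. An unbounded graph has $n$-flows of arbitrarily large gap, namely the $n$-th tensor powers of paths between distant vertices.

**Lemma 5.1 (pushing forward).** Let $\varphi:P\to Y$ be a coarse embedding of graphs that sends adjacent vertices to vertices at distance at most $K$. For every $L\ge1$ there is $L'$ with the following property. If $z$ is an $n$-flow in $P$ of gap at least $L'$, then $Y$ has an $n$-flow of gap at least $L$ supported in the $K$-neighborhood of $\varphi^{\times n}(\operatorname{supp}z)$.

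*Proof.* Send each basis edge $[u,v]$ to a path of length at most $K$ from $\varphi(u)$ to $\varphi(v)$. This defines a linear map $\varphi_\#:C_1(P)\to C_1(Y)$ with $\partial\varphi_\#=\varphi\partial$ and $\delta h\circ\varphi_\#=\delta(h\circ\varphi)$.

Let $z$ go from $A_0$ to $A_1$. If $L'$ is large enough, then $d(\varphi A_0,\varphi A_1)\ge L$. The chain $\varphi_\#^{\otimes n}z$ is then a flow from $\varphi A_0$ to $\varphi A_1$ with the required support. ∎

The next lemma is a version of the Lebesgue covering theorem.

**Lemma 5.2.** Let $\mathcal U_1,\dots,\mathcal U_n$ be 2-disjoint families in $Y^n$ whose members have diameter at most $D$. They do not cover the support of any $n$-flow of gap greater than $2D+2$.

*Proof.* Let $z$ be such a flow, from $A_0$ to $A_1$. Choose $h$ equal to $0$ on the $(D+1)$-neighborhood of $A_0$ and to $1$ on the $(D+1)$-neighborhood of $A_1$. For $y\in Y^n$ put $h_i(y)=h(y_i)$.

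The 1-neighborhoods of the members of $\mathcal U_i$ are disjoint. Pick a point $y^U$ in each nonempty $U\in\mathcal U_i$. Let $f_i$ equal the constant $h_i(y^U)$ on the 1-neighborhood of $U$, and let $f_i=h_i$ outside these neighborhoods. By the choice of $h$, we have $f_i(y)=h_i(y)$ whenever $y_i\in A_0\cup A_1$.

Regard $z$ as a cellular chain in the product of $n$ copies of the geometric realization of $Y$. Extend all the functions multi-affinely over the cubes. We claim that
$$\int_z \mathrm df_1\wedge\dots\wedge\mathrm df_n=\int_z\mathrm dh_1\wedge\dots\wedge\mathrm dh_n=1. \tag{5.1}$$
The second equality is (F2). For the first, replace $h_i$ by $f_i$ one index at a time. By Stokes' theorem, each replacement changes the integral by
$$\pm\int_{\partial z}(f_i-h_i)\bigwedge_{j\ne i}\mathrm dg_j,\qquad g_j\in\{f_j,h_j\}.$$
By (F1), on each face occurring in $\partial z$ some coordinate $y_j$ is a fixed vertex of $A_0\cup A_1$. If $j=i$, then $f_i-h_i$ vanishes on that face. If $j\ne i$, then $g_j$ is constant on it. This proves (5.1).

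If a cube has a vertex in a member of $\mathcal U_i$, then $f_i$ is constant on that cube. So if the families covered $\operatorname{supp}z$, the left side of (5.1) would be zero. ∎

The main lemma says that a flow can avoid one more family at the cost of grouping its variables in pairs. Its proof applies a cubical cap product in every pair simultaneously.

**Lemma 5.3 (halving).** Let $\mathcal V$ be a family of pairwise disjoint subsets of $Y^{2n}=(Y\times Y)^n$, each of diameter at most $D$. Let $z$ be a $2n$-flow in $Y$ of gap greater than $2D$. Then there is an $n$-flow $z'$ in $Y\times Y$, with the same gap, such that every point of $\operatorname{supp}z'$ is a vertex of a cube of $z$ whose vertex set is not contained in any member of $\mathcal V$.

*Proof.* Let $z$ go from $A_0$ to $A_1$, and put $A=A_0\cup A_1$. Write the points of $(Y\times Y)^n$ as $(x_1,y_1,\dots,x_n,y_n)$. The new flow will go from $Y\times A_0$ to $Y\times A_1$, so it will have the same gap.

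**Step 1: the operators.** For $f:Y\times Y\to\mathbb R$, define linear maps $J_f$, $K_f$, $K'_f$ as follows. For basis edges $e=[u,v]$, $e'=[u',v']$ and vertices $x,y$, put
$$
\begin{aligned}
J_f(e\otimes e')&=\big(f(v,u')-f(u,u')\big)\,[(v,u'),(v,v')]\\
&\quad-\big(f(u,v')-f(u,u')\big)\,[(u,v'),(v,v')],\\
K_f(e\otimes y)&=\big(f(v,y)-f(u,y)\big)\,(v,y),\\
K'_f(x\otimes e')&=\big(f(x,v')-f(x,u')\big)\,(x,v').
\end{aligned}
$$
The first map takes values in $C_1(Y\times Y)$, and the other two in $C_0(Y\times Y)$. They satisfy
$$\partial J_f=K_f\circ(1\otimes\partial)-K'_f\circ(\partial\otimes1). \tag{5.2}$$
Indeed, put $a=f(u,u')$, $b=f(v,u')$ and $c=f(u,v')$. Both sides of (5.2) send $e\otimes e'$ to
$$(b-c)(v,v')-(b-a)(v,u')+(c-a)(u,v').$$

The map $J_f$ is linear in $f$, and $J_f=0$ if $f$ is constant. For a product function $F=f_1\otimes\dots\otimes f_n$ on $(Y\times Y)^n$, put
$$J_F=J_{f_1}\otimes\dots\otimes J_{f_n}.$$
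The functions on the vertex set of a cube form the tensor product of the function spaces on its $n$ square factors. Hence multilinearity, applied cube by cube, defines
$$J_F:C_1(Y)^{\otimes2n}\to C_1(Y\times Y)^{\otimes n}$$
for every function $F$ on $(Y\times Y)^n$. The image of a cube depends only on the values of $F$ at its vertices. It is linear in those values and is supported on those vertices.

**Step 2: the function $F$.** Choose $h$ equal to $0$ on the $D$-neighborhood of $A_0$ and to $1$ on the $D$-neighborhood of $A_1$. In each nonempty $V\in\mathcal V$ pick a point $(x_1^V,y_1^V,\dots,x_n^V,y_n^V)$. Define
$$F_0=\prod_{i=1}^nh(x_i),\qquad
F_1=\begin{cases}\prod_{i=1}^n\big(h(x_i)-h(x_i^V)\big)&\text{on }V\in\mathcal V,\\[2pt] 0&\text{outside }\bigcup\mathcal V.\end{cases}$$
Put $F=F_0-F_1$ and $z'=J_Fz$.

On a member $V$, expanding the product shows that $F$ is a linear combination of product functions, each having at least one constant factor. So $J_F$ kills every cube whose vertex set lies in $V$. This proves the assertion about $\operatorname{supp}z'$.

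By the choice of $h$, the function $F_1$ vanishes whenever some $x_i$ lies in $A$. Decompose $F_1$ on the finite set $\operatorname{supp}z$ into point masses. This expresses $z'$ as a finite linear combination of terms
$$(J_{f_1}\otimes\dots\otimes J_{f_n})z \tag{5.3}$$
of two kinds:

- the *main term*, with coefficient 1, in which $f_i(x,y)=h(x)$ for all $i$;
- *correction terms*, in which every $f_i$ vanishes on $A\times Y$.

**Step 3: condition (F1).** In both kinds of term, $f_i$ is constant on $\{x\}\times Y$ for each $x\in A$. Thus $K'_{f_i}$ vanishes on $C_0(A)\otimes C_1(Y)$. By (5.2), applying $\partial_i$ to (5.3) gives
$$(J_{f_1}\otimes\dots\otimes K_{f_i}\otimes\dots\otimes J_{f_n})\,\partial_{2i}z-(J_{f_1}\otimes\dots\otimes K'_{f_i}\otimes\dots\otimes J_{f_n})\,\partial_{2i-1}z .$$
By (F1) for $z$, the second expression is zero, and the first has its $i$-th factor in $C_0(Y\times A)$. So $z'$ satisfies (F1).

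**Step 4: condition (F2).** Put $\hat h(x,y)=h(y)$. Then
$$\delta\hat h\big(J_f(e\otimes e')\big)=\big(f(v,u')-f(u,u')\big)\,\delta h(e'). \tag{5.4}$$
For $f(x,y)=h(x)$ this equals $\delta h(e)\,\delta h(e')$. So $(\delta\hat h)^{\otimes n}$ takes the value $(\delta h)^{\otimes2n}(z)=1$ on the main term.

In general, (5.4) is $\partial\otimes1$ followed by the functional $x\otimes e'\mapsto f(x,u')\,\delta h(e')$. If $f$ vanishes on $A\times Y$, this functional vanishes on $C_0(A)\otimes C_1(Y)$. By (F1) for $\partial_1z$, every correction term therefore contributes zero. Hence $(\delta\hat h)^{\otimes n}(z')=1$. ∎

## 6. Lower bounds

Let $X$ be a metric space, $Y$ an unbounded graph, and $s=(r_1,\dots,r_j)$ a sequence of scales. Say that $(Y,n)$ *obstructs $s$ in $X$* if there are a coarse embedding $\psi:Y^n\to X$ and an integer $c\ge0$ with the following property:

> For all uniformly bounded families $\mathcal U_1,\dots,\mathcal U_j$ in $X$, where $\mathcal U_i$ is $r_i$-disjoint, there is $L\geq 1$ such that, for every $n$-flow $z$ in $Y$ of gap at least $L$, these families do not cover the $c$-neighborhood of $\psi(\operatorname{supp}z)$.

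Note that $\psi$ and $c$ are chosen before the families. Since flows of arbitrarily large gap exist, an obstructed sequence is bad. Lemma 5.2, with $\psi=\mathrm{id}$ and $c=0$, says that
$$(Y,n)\text{ obstructs }(\underbrace{2,\dots,2}_{n})\text{ in }Y^n. \tag{6.1}$$

**Proposition 6.1.** Suppose $(Y,n)$ obstructs $s$ in $X$. Let $Z$ be an unbounded graph such that $Z\times Z$ coarsely embeds in $Y$. Then $(Z,2n)$ obstructs $(s,r)$ in $X$ for some scale $r$.

*Proof.* Take $\psi$ and $c$ as in the definition. Let $\varphi:Z\times Z\to Y$ be a coarse embedding, with constant $K$ as in Lemma 5.1. Put
$$\psi'=\psi\circ\varphi^{\times n}:Z^{2n}\to X .$$
This is a coarse embedding. Choose positive integers $K'$ and $b$ such that $\psi$ sends distances at most $K$ to distances at most $K'$, and $\psi'$ sends distances at most 1 to distances at most $b$. Set
$$c'=c+K',\qquad r=2(c'+b).$$

Let $\mathcal U_1,\dots,\mathcal U_j$ be families for $s$, and let $L$ be the corresponding constant. Let $\mathcal U$ be a further uniformly bounded $r$-disjoint family. The $(c'+b)$-neighborhoods of its members are pairwise disjoint. Their preimages under $\psi'$ form a uniformly bounded family $\mathcal V$ of pairwise disjoint subsets of $Z^{2n}$.

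Let $z$ be a $2n$-flow in $Z$ of sufficiently large gap. Lemma 5.3 gives an $n$-flow $z'$ in $Z\times Z$. Lemma 5.1 then gives an $n$-flow $z''$ in $Y$, of gap at least $L$, supported within distance $K$ of $\varphi^{\times n}(\operatorname{supp}z')$.

By hypothesis, some $x\in X$ within distance $c$ of $\psi(\operatorname{supp}z'')$ is not covered by $\mathcal U_1,\dots,\mathcal U_j$. Thus $d(x,\psi'(p))\le c'$ for some $p\in\operatorname{supp}z'\subset\operatorname{supp}z$.

Suppose $x\in U$ for some $U\in\mathcal U$. Then $\psi'$ maps the vertex set of every cube containing $p$ into the $(c'+b)$-neighborhood of $U$. Every such vertex set would lie in a member of $\mathcal V$, contrary to Lemma 5.3. So $x$ is not covered by $\mathcal U$ either. Hence $\psi'$ and $c'$ have the required property. ∎

**Proof of Theorem C.** By (6.1), $(Y_0,1)$ obstructs the sequence $(2)$ in $Y_0$. Repeated application of Proposition 6.1 gives scales $r_1,r_2,\dots$ such that $(Y_j,2^j)$ obstructs $(2,r_1,\dots,r_j)$ in $Y_0$ for every $j$. All initial segments of $(2,r_1,r_2,\dots)$ are bad, so $Y_0$ does not have APC.

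In particular, an infinite finitely generated group containing a copy of its own square does not have APC. This applies to $F$, whose subgroups supported on $[0,\frac12]$ and $[\frac12,1]$ generate a copy of $F\times F$. The first Grigorchuk group is infinite and finitely generated, and it has a finite-index subgroup $K$ containing a copy of $K\times K$ [H, Ch. VIII]. So $K$, and hence the Grigorchuk group, does not have APC.

Finally, let $G$ be a finitely generated branch group. Thus $G$ acts faithfully and level-transitively on a locally finite rooted tree in which each vertex has at least two children, and the direct product of the rigid vertex stabilizers on each level has finite index in $G$. The rigid stabilizers on level $j$ are conjugate. Let $Y_j$ be one of them, so that $Y_0=G$. A finite power of $Y_j$ has finite index in the infinite group $G$, so $Y_j$ is infinite and finitely generated. Moreover, $Y_j$ contains a copy of $Y_{j+1}\times Y_{j+1}$. The first assertion applies. ∎

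**Proof of Theorem A.** *Upper bound.* For $k=0$ we have $\operatorname{trasdim}\mathbb Z^n=n$. For $k\ge1$, the kernel of the natural map $\Gamma_k^{\,n}\to\mathbb Z^n$ is a direct sum of copies of $\Gamma_{k-1}$. It is solvable of derived length at most $k$. By Corollary 3.2, $\Gamma_k^{\,n}$ has APC and $\operatorname{trasdim}(\Gamma_k^{\,n})\le\omega\cdot k+n$.

*Lower bound.* We prove the following by induction on $k$.

> If $X$ has APC and $(\Gamma_k,m)$ obstructs $s$ in $X$ for some $m$, then $\rho_X(s)\ge\omega\cdot k$.

For $k=0$ there is nothing to prove. Let $k\ge1$ and $t\ge1$. The group $\Gamma_k$ contains $\Gamma_{k-1}^{\,2^t}$. Apply Proposition 6.1 successively with
$$Z=\Gamma_{k-1}^{\,2^{t-1}},\quad\Gamma_{k-1}^{\,2^{t-2}},\quad\dots,\quad\Gamma_{k-1}.$$
We obtain an extension $s'$ of $s$ by $t$ entries that is obstructed by $(\Gamma_{k-1},2^tm)$. By induction,
$$\rho_X(s)\ge\rho_X(s')+t\ge\omega\cdot(k-1)+t.$$
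Since $t$ is arbitrary, $\rho_X(s)\ge\omega\cdot k$.

Now take $X=\Gamma_k^{\,n}$ and the sequence $s=(2,\dots,2)$ of length $n$. By (6.1),
$$\operatorname{trasdim}X\ge\rho_X(s)+n\ge\omega\cdot k+n .$$

*The groups $A\wr\mathbb Z$.* Let $X=A\wr\mathbb Z$, where $A$ is infinite, finitely generated and of finite asymptotic dimension. Theorem B(1) gives $\operatorname{trasdim}X\le\omega+1$. By (6.1), $(X,1)$ obstructs $(2)$ in $X$. The group $X$ contains $A^{2^t}$ for every $t$, so Proposition 6.1, applied as above, gives bad extensions of $(2)$ of every finite length. Hence $\rho_X((2))\ge\omega$ and $\operatorname{trasdim}X\ge\omega+1$. ∎

**Proof of Theorem B(3).** Corollary 3.2 with $N=G$ gives APC and the bound $\omega\cdot k$. It remains to realize every ordinal up to this bound.

The trivial group realizes $0$. For $0\le j<k$ and $n\ge1$, the group $\Gamma_j^{\,n}$ has derived length at most $k$ and realizes $\omega\cdot j+n$.

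For $1\le j\le k$, the group $\bigoplus_{\mathbb N}\Gamma_{j-1}$ has derived length at most $j$, so its dimension is at most $\omega\cdot j$. It contains every $\Gamma_{j-1}^{\,n}$, so its dimension is at least $\sup_n(\omega\cdot(j-1)+n)=\omega\cdot j$. ∎
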